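\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newtheorem*{theo*}{Theorem}
\theoremstyle{remark}
\newtheorem{rk}[theo]{Remark}
\newtheorem{ex}[theo]{Example}

\newcommand{\Ql}{\overline{\mathbb Q_{\ell}}}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Eis}{\operatorname{Eis}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\HH}{\mathrm H}
\newcommand{\B}{\mathcal B}
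\newcommand{\E}{\mathcal E}
\newcommand{\hf}{\tfrac12}

\title{On the cohomology of the supersingular locus of unitary Shimura varieties at arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\parbox{15cm}{\small
\textbf{Abstract} : \it We study the cohomology of the supersingular locus of unitary Shimura varieties at an odd inert prime $p$, with coefficients in the nearby cycles of an arbitrary level at $p$. In signatures $(1,2)$ and $(1,3)$ we describe every cohomology group in terms of automorphic representations. This removes the hypothesis of hyperspecial level from a theorem of Muller. In every signature $(r,s)$, we give a closed formula in each degree for the contribution of the automorphic representations whose semisimple parameter at $p$ is multiplicity free. The proofs split the Hecke operators of Fargues and Scholze under the action of the Weil group, and compare the pieces with parabolic induction.}
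\end{center}

\tableofcontents

\vspace{1cm}

\textbf{\textsc{Introduction:}} The supersingular locus of a PEL Shimura variety is uniformized by a basic Rapoport-Zink space \cite{RZ}. Its cohomology is therefore controlled by the automorphic representations of an inner form $I$ of the global group, and by the cohomology of a tower of $p$-adic analytic spaces on which two groups $G(\Qp)$, $J(\Qp)$ and a Weil group $W$ act. In the Lubin-Tate and Drinfeld cases this local cohomology is known degree by degree \cite{Boy09,Dat}. For unitary groups at an inert prime the picture is fragmentary. Supercuspidal parameters are the subject of the Kottwitz conjecture, which is proved in \cite{BMN} for an odd number of variables, and in \cite{Peng} in general up to a relabelling of the $L$-packets. For the other discrete parameters, \cite{HKW} gives the alternating sum of the cohomology up to non-elliptic representations, without the action of $W$. In signature $(1,n-1)$ the characters of $J(\Qp)$ contribute through a period domain, whose cohomology is computed in \cite{Orlik}. Ito and Mieda have announced a description of the supercuspidal part for $\mathrm{GU}(1,2)$.

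More geometry is available at hyperspecial level. Xiao and Zhu \cite{XZ} describe the irreducible components of the supersingular locus, which govern its top cohomology group. In signature $(1,n-1)$ with $n=3$ or $4$, Muller \cite{Muller} expresses all the cohomology groups in terms of automorphic representations, by means of the Bruhat-Tits stratification of \cite{VW}. The purpose of this paper is to extend his theorem to every level at $p$, and to obtain a formula valid in every signature for a large class of representations.

Let $p$ be odd, let $E=\mathbb Q_{p^2}$, and let $V^+$ and $V^-$ be the two hermitian spaces of dimension $n$ over $E$, where $V^+$ has a self-dual lattice. Their isometry groups are denoted by $U_n^{\pm}$. We fix a signature $(r,s)$ with $r+s=n$, and we put $d=rs$ and $\epsilon=(-1)^r$. Then $G=\mathrm{GU}(V^+)$ and $J=\mathrm{GU}(V^{\epsilon})$. The subgroup $G^+=E^{\times}U_n^+$ has index at most $2$ in $G(\Qp)$ and contains all its compact subgroups.

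Consider a unitary PEL Shimura variety of signature $(r,s)$ for a group $\mathbb G$ with $\mathbb G_{\Qp}=G$, and the local system $\mathcal L_{\xi}$ attached to an irreducible algebraic representation $\xi$. Let $\mathrm{Sh}_K^{\mathrm{ss}}$ be the open analytic subspace of points with supersingular reduction. We study
$$\HH^i_{\mathrm{ss}}(\xi):=\varinjlim_{K_p,K^p}\HH^i(\mathrm{Sh}^{\mathrm{ss}}_{K_pK^p}\widehat{\otimes}\,\mathbb C_p,\mathcal L_{\xi}).$$
This is the cohomology of the supersingular locus $\overline{\mathrm S}^{\mathrm{ss}}$ with coefficients in the nearby cycles of the whole tower. Its invariants under a hyperspecial subgroup $K_0$ are the groups $\HH^i(\overline{\mathrm S}^{\mathrm{ss}}\otimes\overline{\mathbb F_p},\overline{\mathcal L_{\xi}})$ considered in \cite{Muller}. Uniformization gives a $\mathbb G(\mathbb A_f^p)\times G^+\times W$-equivariant isomorphism
\begin{equation}\label{global}\tag{$*$}
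\HH^i_{\mathrm{ss}}(\xi)\simeq\bigoplus_{\Pi\in\mathcal A_{\xi}(I)}\ \bigoplus_{\pi\subset\Pi_p|_{U_n^{\epsilon}}}\Pi^p\otimes\E^i(\pi)\otimes\eta_{\Pi_p}(-d/2).
\end{equation}
Here $\mathcal A_{\xi}(I)$ is the multiset of automorphic representations of $I$ with $\Pi_{\infty}=\xi^{\vee}$, and $\pi$ runs over the one or two irreducible summands of the restriction of $\Pi_p$. The character $\eta_{\Pi_p}$ of $W$ depends only on the central character of $\Pi_p$. The problem is to compute the $U_n^+\times W$-modules $\E^i(\pi)$.

An irreducible representation $\pi$ has a semisimple parameter $\phi$, which is an $n$-dimensional representation of $W$ isomorphic to its conjugate dual $\phi^{\dagger}$. Assume first that $\phi$ is multiplicity free. A \textbf{link} is a pair $(\sigma,\sigma(1))$ of constituents of $\phi$. If $\sigma(1)=\sigma^{\dagger}$, we require in addition that $\sigma(\hf)\boxtimes S_2$ be conjugate self-dual of sign $(-1)^{n-1}$, and we call the link \textbf{central}. Let $X$ be the abelian group with one generator $e_{\sigma}$ for each constituent, subject to $e_{\sigma^{\dagger}}=-e_{\sigma}$. Let $\Delta$ be the set of elements $\alpha=e_{\sigma(1)}-e_{\sigma}$ given by the links. For a central link we put $\alpha/2:=e_{\sigma(1)}$. Let $X_0\subset X$ be the subgroup of elements
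$$v=\sum_{\alpha\in\Delta}v_{\alpha}\alpha+\sum_{\rho=\rho^{\dagger}}v_{\rho}e_{\rho},$$
where $v_{\rho}\in\mathbb Z/2\mathbb Z$, and where $v_{\alpha}$ lies in $\hf\mathbb Z$ if $\alpha$ is central and in $\mathbb Z$ otherwise. The irreducible representations $\pi_v$ of $U_n^{\pm}$ with parameter $\phi$ are indexed by the cube $Q\subset X_0$ defined by $0\leq v_{\alpha}\leq1$, see Section 1.3. For $v\in X_0$, let $c(v)\in Q$ be obtained by replacing each $v_{\alpha}$ with the nearest element of $[0,1]\cap(v_{\alpha}+\mathbb Z)$, and put
$$h(v):=\sum_{\alpha\in\Delta}\min(2v_{\alpha},1).$$

\begin{theo*}
Let the signature $(r,s)$ be arbitrary, let $\phi$ be multiplicity free and let $\pi_v$ be a representation of $U_n^{\epsilon}$. Then
$$\E^i(\pi_v)\simeq\bigoplus_{(r_{\sigma})}\pi_{c(v-\lambda)}\boxtimes\bigotimes_{\sigma}\textstyle\bigwedge^{r_{\sigma}}\sigma,\qquad\lambda:=\sum_{\sigma}r_{\sigma}e_{\sigma}.$$
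The sum runs over the families $0\leq r_{\sigma}\leq\dim\sigma$ of sum $r$ such that $\lambda\in X_0$ and $i=d+h(v-\lambda)-h(v)$.
\end{theo*}

No temperedness or genericity is assumed. When all the constituents are conjugate self-dual, the theorem is the Kottwitz conjecture, with the endoscopic labelling also for even $n$. Taking $K_0$-invariants gives a formula for the usual cohomology of $\overline{\mathrm S}^{\mathrm{ss}}$ in every signature, see Corollary \ref{hyperspecial}. In the signatures treated by Muller, we can handle all parameters.

\begin{theo*}
Assume that the signature is $(1,n-1)$ with $n=3$ or $4$. Then $\HH^i_{\mathrm{ss}}(\xi)$ is given by \eqref{global}, where $\E^i(\pi)$ is given by the previous theorem unless $\pi$ belongs to one of the following three families.
\begin{enumerate}[label=\upshape(\arabic*)]
\item The representation $\pi$ is a summand of $\chi\rtimes\tau$, where $\chi=\chi^{\dagger}$ is a character and $\tau$ is an irreducible representation of the compact group $U_{n-2}^-$. Then
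$$\E^i(\chi\rtimes\tau)\simeq\chi\rtimes\E^{i-2}(\tau),$$
and the previous theorem applies to $\tau$. If $\chi\rtimes\tau=\pi\oplus\pi'$ is reducible, then each term $(\chi\rtimes\tau')\boxtimes\sigma$ on the right has two indecomposable summands, one in $\E^i(\pi)$ and one in $\E^i(\pi')$.
\item We have $n=4$ and $\pi=\rho(\hf)\rtimes\kappa$, where $\kappa$ is a character of $U_2^-$ with parameter $\rho(\hf)\oplus\rho(-\hf)$. View $\kappa$ also as a character of $U_2^+$, with twisted Steinberg representation $\St_{\kappa}$. The non-zero groups are
$$\E^2(\pi)\simeq(\rho(\hf)\rtimes\kappa)\boxtimes\rho(\hf),\qquad\E^3(\pi)\simeq(\rho(-\hf)\rtimes\St_{\kappa})\boxtimes\rho(-\hf).$$
\item We have $n=4$ and $\pi$ is one of the two supercuspidal representations $\tau_{\pm}$ with Langlands parameter $\rho\boxtimes(S_3\oplus S_1)$. The group $U_4^+$ has five irreducible representations with the same semisimple parameter: two discrete series $\delta_{\pm}$, their Aubert duals $L_{\pm}$, and a fifth one $\Theta$. For $\tau=\tau_+\oplus\tau_-$ the non-zero groups are
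$$\E^1(\tau)\simeq(L_+\oplus L_-)\boxtimes\rho(1),\quad\E^2(\tau)\simeq\Theta^{\oplus2}\boxtimes\rho,\quad\E^3(\tau)\simeq(\delta_+\oplus\delta_-)\boxtimes\rho(-1),$$
and each of $\tau_{\pm}$ contributes one irreducible summand to each of them.
\end{enumerate}
\end{theo*}

One would like such a list in every signature. We do not obtain it: for $n\geq5$ and in signature $(2,2)$, the parameters with a repeated constituent are not treated. We also do not determine the monodromy operator in general, nor the extension of the action from $G^+$ to $G(\Qp)$ when $n$ is even.

Our method does not use the geometry of the special fiber. We split the Hecke operators of \cite{FS} by means of the spectral action, as is done for supercuspidal parameters in \cite{FS,BMHN,Peng}. The pieces commute with geometric Eisenstein series, by an elementary parabolic analogue of the filtration in \cite{Hamann}. This reduces the first theorem to groups of corank one. There we combine the Lubin-Tate case and \cite{HKW} with a global bound on the degrees, obtained in the manner of \cite{Boy99,Fargues,Hansen}. The shape of the answer is suggested by the categorical local Langlands conjecture \cite{Beijing,HM}, but we do not use that conjecture. Like \cite{HKW} and \cite{Peng}, we rely on the endoscopic classification for unitary groups \cite{Mok,KMSW}.\\

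\textbf{\textsc{Notations:}} We fix $\ell\neq p$ and an isomorphism $\Ql\simeq\mathbb C$. The group $W$ is the Weil group of $E$, and $\mathrm{Frob}$ is a geometric Frobenius, which corresponds to a uniformizer under class field theory. We write $\sigma(x)$ for the twist of $\sigma$ by the unramified character $\mathrm{Frob}\mapsto p^{-2x}$. In the formulas, an $\ell$-adic representation of $W$ stands for the smooth representation underlying its Weil-Deligne representation. Irreducible $k$-dimensional representations of $W$ are identified with supercuspidal representations of $\GL_k(E)$. The symbols $\times$ and $\rtimes$ denote normalized parabolic induction, and $S_a$ is the irreducible representation of $\mathrm{SL}_2$ of dimension $a$. A representation of $U_n$ means a representation of $U_n^+$ or of $U_n^-$. Cohomology of analytic spaces is always taken over $\mathbb C_p$.

\section{The unitary Rapoport-Zink tower of signature $(r,s)$}

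\subsection{From similitudes to isometries}

The basic Rapoport-Zink tower $(\mathcal M_K)$ of signature $(r,s)$ is the local Shimura variety of a datum $(G,b,\mu)$, see \cite{SW} Lecture 24. Let $Z$ be the center of $G$. Over $E$ we write $\mu=\mu_1\mu_Z$, where $\mu_Z$ is central and $\mu_1$ is a cocharacter of $\mathrm U(V^+)$ with $s$ weights equal to zero. Let $(\mathcal N_K)$ be the basic tower of $(\mathrm U(V^+),\mu_1)$. For a smooth representation $\pi$ of $U_n^{\epsilon}$ we define
$$\B^{(r)}\pi:=\varinjlim_K\mathrm R\Gamma_c(\mathcal N_K,\Ql)\otimes^{\mathbb L}_{U_n^{\epsilon}}\pi\,[d](d/2),\qquad\E^i(\pi):=\HH^{d-i}\big(\B^{(r)}(\pi^{\vee})\big)^{\vee}.$$
We write $\B=\B^{(1)}$. Exchanging the roles of $V^+$ and $V^-$ defines $\B$ on the representations of $U_n^+$ as well.

The tower of $(Z,\mu_Z)$ is an $E^{\times}$-torsor $\mathcal Z_{\infty}$, which attaches a character of $W$ to every character of $E^{\times}$. If $\Pi_p$ is an irreducible representation of $J(\Qp)$, we denote by $\eta_{\Pi_p}$ the character attached to its central character.

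\begin{lem}\label{similitude}
There is a $G^+\times W$-equivariant isomorphism
$$\varinjlim_K\mathrm R\Gamma_c(\mathcal M_K,\Ql)\otimes^{\mathbb L}_{J(\Qp)}\Pi_p\,[d](d/2)\simeq\B^{(r)}(\Pi_p|_{U_n^{\epsilon}})\otimes\eta_{\Pi_p},$$
where $E^{\times}$ acts on the right through the central character of $\Pi_p$.
\end{lem}

\begin{proof}
The morphism $\mathrm U(V^+)\times Z\to G$ induces a map $\mathcal N_{\infty}\times\mathcal Z_{\infty}\to\mathcal M_{\infty}$ of torsors over the same period domain. Its image is the quotient by the compact kernel of $U_n^+\times E^{\times}\to G^+$. The space $\mathcal M_{\infty}$ is the disjoint union of one or two translates of this image, according as $n$ is odd or even. The group $J(\Qp)$ permutes them transitively with stabilizer $E^{\times}U_n^{\epsilon}$. We conclude by Shapiro's lemma and the K\"unneth formula.
\end{proof}

\subsection{The discrete series of unitary groups}

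We collect the results that we need. An irreducible representation $\rho\boxtimes S_a$ is called \textbf{good} if it is conjugate self-dual of sign $(-1)^{n-1}$. By \cite{Mok,KMSW}, a discrete series $\pi$ of $U_n$ corresponds to an $n$-dimensional sum $\psi=\bigoplus\psi_i$ of distinct good representations, together with a sign on each $\psi_i$. The product of the signs determines the hermitian space. We write $\pi\langle\psi_i\rangle$ for the discrete series obtained by changing the sign on $\psi_i$. This operation is compatible with contragredients \cite{Kaletha}. The following facts are due to M\oe glin \cite{Moe07,Moe14}.

\begin{enumerate}[label={--},noitemsep]
\item The representation $\pi$ is supercuspidal if and only if every summand $\rho\boxtimes S_2$ has sign $-1$, and every summand $\rho\boxtimes S_a$ with $a\geq3$ is accompanied by $\rho\boxtimes S_{a-2}$ with the opposite sign.
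\item Let $\tau$ be supercuspidal, let $\rho$ be unitary and let $x\geq0$. Then $\rho(x)\rtimes\tau$ is reducible if and only if $\rho=\rho^{\dagger}$ and $x=(a+1)/2$. Here $a$ is the largest integer such that $\rho\boxtimes S_a$ occurs in the parameter of $\tau$. If there is none, then $a=-1$ when $\rho$ is good and $a=0$ otherwise.
\item If moreover $x>0$, there are non-split exact sequences
$$0\to\delta\to\rho(x)\rtimes\tau\to L\to0,\qquad0\to L\to\rho(-x)\rtimes\tau\to\delta\to0,$$
where $\delta$ and $L$ are irreducible, with Jacquet modules $\rho(x)\boxtimes\tau$ and $\rho(-x)\boxtimes\tau$. The discrete series $\delta$ is obtained from $\tau$ by replacing $\rho\boxtimes S_a$ with $\rho\boxtimes S_{a+2}$ and keeping all the signs. If $a=0$, the new sign is $+1$.
\end{enumerate}
We call $(\delta,L)$ a \textbf{corank one pair}.

There is no higher $\Ext$ between discrete series of $U_n$ \cite{Meyer}. By cohomological duality \cite{SS}, there is none between their Aubert duals either. This gives the following lemma.

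\begin{lem}\label{rigid}
Let $\mathcal K$ be an indecomposable complex of representations of $U_n$ whose total cohomology has finite length. If the constituents are all discrete series, or all Aubert duals of discrete series, then $\mathcal K$ is a shift of an irreducible representation.
\end{lem}

We write $\equiv$ for the equality of virtual characters on the regular elliptic set. For the elliptic pairing, the discrete series are orthonormal, and representations with distinct cuspidal supports are orthogonal \cite{SS}. A properly induced representation is $\equiv0$, so that $[L]\equiv-[\delta]$ for a corank one pair. In our situation, \cite{HKW} Theorem 1.0.2 reads as follows.

\begin{theo}\label{HKW}
If $\pi$ is a discrete series with parameter $\bigoplus\psi_i$, then $[\B\pi]\equiv\sum_i\dim(\psi_i)\,[\pi\langle\psi_i\rangle]$.
\end{theo}

\subsection{Representations with a multiplicity free parameter}

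Let $\phi$ be a multiplicity free semisimple parameter. We use the notations $X,X_0,\Delta,Q$ of the introduction. The links make the set of constituents into a disjoint union of paths, which are permuted by $\dagger$. It follows that $\Delta$ is linearly independent in $X\otimes\mathbb R$, and that the coordinates of an element of $X_0$ are well defined.

If $\Gamma$ is a set of constituents which is disjoint from $\Gamma^{\dagger}$, let $\deg_{\Gamma}:X\to\mathbb Z$ send $e_{\sigma}$ to $1$ if $\sigma\in\Gamma$, to $-1$ if $\sigma\in\Gamma^{\dagger}$, and to $0$ otherwise. Then $X_0$ is the common kernel of the maps $\deg_{\Gamma}$, where $\Gamma$ runs over the connected components such that $\Gamma\neq\Gamma^{\dagger}$.

Let $v\in Q$. We define a supercuspidal representation $\tau_v$ as follows. Its parameter contains each constituent $\rho=\rho^{\dagger}$, with sign $(-1)^{v_{\rho}}$. It also contains $\rho\boxtimes S_2$, with sign $-1$, for each central link $\alpha=2e_{\rho(1/2)}$ such that $v_{\alpha}=\hf$. Arrange the remaining constituents in a list
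$$\sigma_1,\ldots,\sigma_k,\ (\text{constituents of the parameter of }\tau_v),\ \sigma_k^{\dagger},\ldots,\sigma_1^{\dagger}.$$
The list is \textbf{adapted to} $v$ if, for every $\alpha=e_{\sigma(1)}-e_{\sigma}$ with $v_{\alpha}\neq\hf$, the term $\sigma(1)$ precedes $\sigma$ exactly when $v_{\alpha}=1$. Adapted lists exist because $\Delta$ is linearly independent. We define $\pi_v$ to be the socle of $\sigma_1\times\cdots\times\sigma_k\rtimes\tau_v$ for an adapted list.

By Section 1.2, these are all the cuspidal supports with parameter $\phi$. They are regular, and the reducible corank one inductions correspond to the links with $v_{\alpha}\neq\hf$. Rodier's theorem, in the generality of \cite{Rodier,Luo}, then gives the following classification.

\begin{prop}\label{rodier}
The representation $\pi_v$ is irreducible and does not depend on the adapted list. The map $v\mapsto\pi_v$ is a bijection from $Q$ onto the set of irreducible representations of $U_n$ with parameter $\phi$. The cuspidal Jacquet modules of $\pi_v$ consist of the lists adapted to $v$, each with multiplicity one.
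\end{prop}

Together with the geometric lemma, this determines the constituents of any representation with parameter $\phi$ which is induced from an irreducible one. The coordinates of the links inside the Levi subgroup are prescribed, and the other coordinates take the values $0$ and $1$ freely.

\section{Shimura variety and $p$-adic uniformization at arbitrary level}

We take a PEL datum as in \cite{Muller} Section 3, but of signature $(r,s)$. Thus it is given by a central simple algebra over an imaginary quadratic field in which $p$ is inert, and it is unramified at $p$. The inner form $I$ is compact modulo center at infinity, isomorphic to $J$ at $p$, and isomorphic to $\mathbb G$ elsewhere.

\begin{prop}\label{uniformization}
The isomorphism \eqref{global} holds.
\end{prop}

\begin{proof}
The uniformization theorem of \cite{RZ} gives
\begin{equation}\label{compact}
\varinjlim_K\mathrm R\Gamma_c(\mathrm{Sh}_K^{\mathrm{ss}},\mathcal L_{\xi})\simeq\bigoplus_{\Pi\in\mathcal A_{\xi}(I)}\Pi^p\otimes\varinjlim_{K_p}\mathrm R\Gamma_c(\mathcal M_{K_p},\Ql)\otimes^{\mathbb L}_{J(\Qp)}\Pi_p.
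\end{equation}
This is the derived form of the spectral sequence of \cite{Fargues} Th\'eor\`eme 4.5.12, see \cite{Hansen}. We apply it to $\xi^{\vee}$, and then use Lemma \ref{similitude} and Poincar\'e duality on $\mathrm{Sh}_K^{\mathrm{ss}}$.
\end{proof}

We also use uniformization in the other direction, in order to control the local cohomology.

\begin{prop}\label{globalbound}
Let $\pi$ be a discrete series of $U_n^-$. There is a semisimple admissible representation $\mathcal A$ of $U_n^-$ containing $\pi$, and an exact sequence of admissible $U_n^+\times W$-modules
$$\cdots\to\HH^i(\B\mathcal A)\to H^i\to Y^i\to\HH^{i+1}(\B\mathcal A)\to\cdots$$
with the following properties.
\begin{enumerate}[label=\upshape(\arabic*),noitemsep]
\item We have $H^i=0$ for $i\neq0$. The module $H^0$ is semisimple over $U_n^+$, and it satisfies the weight-monodromy property with weight $0$.
\item The $U_n^+$-module $Y^i$ has no supercuspidal subquotient, and no member of a corank one pair is a direct summand of it.
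\end{enumerate}
In particular, supercuspidal representations occur in $\HH^i(\B\pi)$ only for $i=0$. A member of a corank one pair can be a direct summand of $\HH^i(\B\pi)$ only for $i=0,1$.
\end{prop}

\begin{proof}
Choose a datum of signature $(1,n-1)$ given by a division algebra, as in \cite{HT} I.7, so that the Shimura varieties are projective. Choose $\xi$ of regular highest weight. By limit multiplicities \cite{Clozel}, there is $\Pi\in\mathcal A_{\xi}(I)$ such that $\Pi_p$ contains $\pi$. Fix $K^p$ such that $(\Pi^p)^{K^p}\neq0$. Consider the excision sequence for $\mathrm{Sh}^{\mathrm{ss}}\subset\mathrm{Sh}$, pass to the limit over $K_p$, and keep the part on which $E^{\times}$ acts by the central character of $\Pi_p$. After a shift by $d$ and a twist by $\eta_{\Pi_p}^{-1}(d/2)$, it has the required form by \eqref{compact}.

By Matsushima's formula and the regularity of $\xi$, the cohomology of the Shimura variety is semisimple over $G(\Qp)$ and lies in the middle degree. By \cite{HT} Chapters VI and VII, its Galois semisimplification is a sum of twists of the representations attached to conjugate self-dual cuspidal representations of $\GL_n$ which are square integrable at some finite place. These satisfy the weight-monodromy property at $p$ by \cite{TY}, and this property is stable under extensions. This proves (1).

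The other Newton strata are indexed by $1\leq k\leq n/2$. Over the tube of the $k$-th stratum, the Hodge-Newton filtration cuts out an isotropic subspace of dimension $k$ in the rational Tate module \cite{Shen}. Hence, in each degree, the nearby cycle cohomology of this stratum is induced from an admissible representation of the corresponding maximal parabolic subgroup $P_k$. The unipotent radical acts trivially on such a representation. This is Boyer's argument \cite{Boy99}, and it gives the first assertion of (2).

Let $(\delta,L)$ be the pair of $\rho(x)\rtimes\tau$. Only the stratum with $k=\dim\rho$ contributes to its Bernstein block. If $\delta$ were a direct summand of $Y^i$, it would therefore be a direct summand of a representation parabolically induced from $P_k$. By Frobenius reciprocity the inclusion would factor through $\delta\to\rho(x)\rtimes\tau$, and this map would split, which is absurd. The same argument applies to $L$. The last assertions follow from the exact sequence, which gives $\HH^i(\B\mathcal A)\simeq Y^{i-1}$ for $i\neq0,1$.
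\end{proof}

\section{Hecke operators and parabolic induction}

\subsection{The isotypic components of the Hecke operator}

Let $\Bun_n$ be the stack of $\mathrm U(V^+)$-bundles on the Fargues-Fontaine curve. It classifies hermitian vector bundles of rank $n$ on the curve attached to $E$. Its semistable locus is the open substack
$$j:[*/U_n^+]\sqcup[*/U_n^-]\hookrightarrow\Bun_n.$$
We write $i_b$ for the inclusion of an arbitrary stratum. We work with the derived category of $\Ql$-sheaves of \cite{FS}, and with the six functors as in \cite{HM}.

Let $D$ be a divisor of degree one, with conjugate $\overline D$. If $\mathcal F$ is a hermitian bundle, a line in $\mathcal F(D)/\mathcal F$ determines a hermitian bundle $\mathcal F'$ which is larger than $\mathcal F$ at $D$ and smaller at $\overline D$. Let $T$ be the pull-push functor from $\mathcal F$ to $\mathcal F'$, followed by $[n-1](\frac{n-1}{2})$. It takes values in sheaves with an action of $W$.

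By \cite{FS} Chapters IX and X, perfect complexes on the stack of parameters act on sheaves on $\Bun_n$. The functor $T$ is the action of the tautological bundle $\mathcal V$ of rank $n$, and
\begin{equation}\label{hecke}
\B^{(r)}\pi\simeq j^*\big(\textstyle\bigwedge^r\mathcal V*j_!\pi\big).
\end{equation}
We identify the field of definition of $\mu_1$ with $E$ in such a way that \eqref{hecke} holds. The other identification conjugates all the representations of $W$. Hecke operators preserve the Fargues-Scholze parameter, compactness and admissibility, so that the stalks of $Tj_!\pi$ have finite length if $\pi$ has. The Fargues-Scholze parameter is the semisimplified Langlands parameter, by \cite{Peng} for $U_n$ and by \cite{FS,HKW} for the inner forms of $\GL_k$.

Fix a semisimple parameter $\phi$. Let $\mathcal O_{\phi}$ be the completed local ring of the coarse moduli space of parameters at $\phi$. We extend scalars to $\mathcal O_{\phi}$, both in the category of sheaves and in the stack of parameters. This does not affect sheaves of finite length with parameter $\phi$. View $\mathcal V$ as a family of Weil-Deligne representations. Decomposing it under the inertia and applying Hensel's lemma to the Frobenius, we get
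\begin{equation}\label{split}
\mathcal V=\bigoplus_{\sigma}\mathcal V_{\sigma}\otimes\sigma,\qquad\mathcal V_{\sigma}^{\vee}\simeq\mathcal V_{\sigma^{\dagger}}.
\end{equation}
The rank of $\mathcal V_{\sigma}$ is the multiplicity of $\sigma$ in $\phi$. The action of $W$ on $\mathcal V_{\sigma}$ is unramified, and $\mathrm{Frob}$ acts by $\exp(t)$ with $t$ topologically nilpotent. The monodromy operator maps the $\sigma$-part of $\mathcal V$ to the $\sigma(1)$-part.

Let $T_{\sigma}$ be the action of $\mathcal V_{\sigma}$, and put $\B_{\sigma}:=j^*T_{\sigma}j_!$. Thus $\B=\bigoplus\B_{\sigma}\boxtimes\sigma$. The functors $T_{\sigma}$ commute with each other, and $T_{\sigma^{\dagger}}$ is adjoint to $T_{\sigma}$ on both sides. If $\sigma$ has multiplicity one then $T_{\sigma}$ is an equivalence, so that $T_{\sigma}j_!\pi$ is indecomposable for every irreducible $\pi$. If $\phi$ is multiplicity free, we obtain an equivalence $T_{\lambda}$ for every $\lambda\in X$.

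The object $T_{\sigma}\mathcal K$ can also be recovered from the action of $W$ on $T\mathcal K$. It is the image of a primitive idempotent belonging to $\sigma$ in the finite $\mathcal O_{\phi}$-algebra generated by $W$. Therefore a $W$-equivariant filtration of $T\mathcal K$ induces a filtration of $T_{\sigma}\mathcal K$.

For vector bundles of rank $k$ there are two similar operators. The operator $T^+$ enlarges the bundle at $D$, and $T^-$ shrinks it at $\overline D$. They are the actions of the tautological bundle and of its conjugate dual. If $\sigma$ has multiplicity one in the parameter, then $T^-_{\sigma^{\dagger}}$ is inverse to $T^+_{\sigma}$. If $\sigma$ does not occur, both are zero.

\subsection{The filtration on Eisenstein series}

Let $P$ be a parabolic subgroup with Levi factor $M=\GL_{k_1}(E)\times\cdots\times\GL_{k_m}(E)\times U_{n_0}$. The stack $\Bun_P$ classifies self-dual flags $0=\mathcal F_0\subset\cdots\subset\mathcal F_{2m+1}=\mathcal F$, and it has projections $\mathfrak p$ to $\Bun_n$ and $\mathfrak q$ to $\Bun_M$. Let $f_i$ be the rank of $\mathcal F_i$ and put $c_i:=f_{i-1}+f_i-n$. The square root $\delta_P^{1/2}$ of the modulus character is $|\det|^{-c_i/2}$ on the $i$-th factor, and it defines a local system on $\Bun_M$. As in \cite{HI}, we put
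$$\Eis(\mathcal G):=\mathfrak p_!\mathfrak q^*(\mathcal G\otimes\delta_P^{1/2})\Big[\sum_{i\leq m}c_i\deg(\mathcal F_i/\mathcal F_{i-1})\Big],$$
the shift being taken on each connected component. We need the following properties. The first two are immediate from semistability. For the third one see \cite{FS} V.3 and VII.7, and \cite{HI} Section 4.

\begin{enumerate}[label=(E\arabic*),noitemsep]
\item On the components where all the degrees vanish, $\Eis\circ j_!\simeq j_!\circ\mathrm{Ind}_P$ and $j^*\circ\Eis\simeq\mathrm{Ind}_P\circ j^*$.
\item On the components where $\deg\mathcal F_1>0$, we have $j^*\circ\Eis=0$.
\item Let $P$ be maximal, and let $b$ be the image of a semistable point of $\Bun_M$ with $\deg\mathcal F_1=\pm1$. Up to a shift and a twist by a character, $\Eis\circ j_!$ at this point is $i_{b!}$ in degree $1$. In degree $-1$ it is the fully faithful left adjoint $i_{b\sharp}$ of $i_b^*$.
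\end{enumerate}

Let $T_i^{\pm}$ be the Hecke operators of the $i$-th linear factor of $M$, and let $T^0$ be that of the unitary factor. For Borel subgroups, the next statement is a case of \cite{Hamann} Theorem 6.1.

\begin{prop}\label{filtration}
The sheaf $T\Eis(\mathcal G)$ has a $W$-equivariant filtration, functorial in $\mathcal G$. Starting from the subobject, its graded pieces are the images under $\Eis$ of
$$T_1^-\mathcal G,\ \ldots,\ T_m^-\mathcal G,\ T^0\mathcal G,\ T_m^+\mathcal G,\ \ldots,\ T_1^+\mathcal G.$$
\end{prop}

\begin{proof}
By base change, $T\mathfrak p_!\mathfrak q^*\mathcal G$ is a direct image from the bundle of lines in $\mathcal F(D)/\mathcal F$ over $\Bun_P$. Let $Z_i$ be the stratum where the line lies in the fiber of $\mathcal F_i$ but not in that of $\mathcal F_{i-1}$. The open stratum is $Z_{2m+1}$. Excision gives a filtration indexed by these strata.

On $Z_i$ the flag extends to a flag of subbundles $\mathcal F'_{\bullet}$ of $\mathcal F'$. The $i$-th graded piece is enlarged at $D$, its dual is shrunk at $\overline D$, and nothing else changes. Thus the graded bundles are related by the correspondence defining an operator $T_i$ of the list. It is $T_i^+$ if $i\leq m$, it is $T^0$ if $i=m+1$, and it is $T^-_{2m+2-i}$ otherwise.

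Conversely, $\mathcal F$ is recovered from $\mathcal F'$ by a hyperplane of the fiber at $D$ which contains the fiber of $\mathcal F'_{i-1}$ but not that of $\mathcal F'_i$. The modification of the graded bundle only records the trace of this hyperplane on $\mathcal F'_i$. Hence $Z_i$ is a bundle of affine spaces of dimension $n-f_i$ over the pullback to $\Bun_P$ of the correspondence of $T_i$. Since
$$(n-1)-(f_i-f_{i-1}-1)-2(n-f_i)=c_i,$$
the stratum $Z_i$ contributes $\mathfrak p_!\mathfrak q^*(T_i\mathcal G)[c_i](c_i/2)$. The shift is absorbed by the one in the definition of $\Eis$. The Tate twist is absorbed too, because $T_i(\mathcal G\otimes\delta_P^{1/2})\simeq T_i\mathcal G\otimes\delta_P^{1/2}(-c_i/2)$ by class field theory. Everything is defined over the moduli space of the divisor $D$, so that the filtration is $W$-equivariant.
\end{proof}

\begin{corol}\label{commute}
If $\sigma$ has multiplicity one in $\phi$, then $T_{\sigma}\Eis\simeq\Eis T_{\sigma}$, where on the right $T_{\sigma}$ is the $\sigma$-part of the only operator of the list in which $\sigma$ occurs. If $\phi$ is multiplicity free, and if $\pi'$ has cuspidal support $\Gamma$ with $\deg_{\Gamma}(\lambda)>0$, then
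$$j^*T_{\lambda}j_!(\pi'\rtimes\pi'')=0.$$
\end{corol}

\begin{proof}
Take $\sigma$-parts in Proposition \ref{filtration}. For the second assertion, (E1) gives $T_{\lambda}j_!(\pi'\rtimes\pi'')\simeq\Eis(T_{\lambda}j_!(\pi'\boxtimes\pi''))$. The sheaf inside $\Eis$ lies in degree $\deg_{\Gamma}(\lambda)$, so (E2) applies.
\end{proof}

\subsection{Three consequences}

The first two lemmas hold for any parameter. If $\pi'\boxtimes\pi''$ is an irreducible representation of a maximal Levi subgroup, we call the parameter of $\pi'$ its \textbf{linear part}.

\begin{lem}\label{support}
Let $\pi$ be irreducible. Assume that $\sigma$ does not occur in the linear part of any constituent of a Jacquet module of $\pi$ along a maximal parabolic subgroup. Then $T_{\sigma}j_!\pi\simeq j_!\B_{\sigma}\pi$. In particular this holds for every $\sigma$ if $\pi$ is supercuspidal.
\end{lem}

\begin{proof}
Suppose that $T_{\sigma}j_!\pi$ has a non-zero stalk at a non-semistable point. Choose such a point $b$ which is closed among them. Then there is a non-zero map from $T_{\sigma}j_!\pi$ to a shift of $i_{b!}\Sigma$, with $\Sigma$ irreducible. The bundle at $b$ is a modification of a semistable one, so that its subbundles have degree at most $1$. Its part of positive slopes is therefore stable of degree $1$. By (E3), $i_{b!}\Sigma$ is a shift of $\Eis(\mathcal G)$, where $P$ is maximal and $\mathcal G$ lies in degree $1$. Proposition \ref{filtration}, (E2) and (E1) give
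$$\RHom(T_{\sigma}j_!\pi,\Eis\mathcal G)\simeq\RHom(\pi,j^*T_{\sigma^{\dagger}}\Eis\mathcal G)\simeq\RHom(\pi,\mathrm{Ind}_P\,j^*T^-_{\sigma^{\dagger}}\mathcal G).$$
The linear part of every constituent of $j^*T^-_{\sigma^{\dagger}}\mathcal G$ contains $\sigma$. Hence the last term vanishes by Frobenius reciprocity, which is a contradiction.
\end{proof}

\begin{lem}\label{jacquet}
Let $\tau$ be supercuspidal. For every irreducible representation $\pi'\boxtimes\pi''$ of a maximal Levi subgroup, we have
$$\RHom(\B_{\sigma}\tau,\pi'\rtimes\pi'')\simeq\RHom\big(\tau,j^*\Eis(T^-_{\sigma^{\dagger}}j_!\pi'\boxtimes j_!\pi'')\big).$$
In particular, $\sigma$ occurs in the linear part of every constituent of the Jacquet modules of $\B_{\sigma}\tau$ along the maximal parabolic subgroups.
\end{lem}

\begin{proof}
By Lemma \ref{support} and adjunction, the left side is $\RHom(\tau,\B_{\sigma^{\dagger}}(\pi'\rtimes\pi''))$. In Proposition \ref{filtration}, the piece given by $T^+$ is killed by $j^*$. The piece given by $T^0$ is parabolically induced, hence orthogonal to $\tau$. This proves the formula. Its right side vanishes unless $\sigma$ occurs in the parameter of $\pi'$, and the second assertion follows by Frobenius reciprocity.
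\end{proof}

\begin{lem}\label{propagate}
Let $\phi$ be multiplicity free, let $\lambda\in X$ and let $m\in\mathbb Z$. Consider a family of representations $\mathcal I$ of finite length with parameter $\phi$, such that $T_{\lambda}j_!\mathcal I\simeq j_!\mathcal I'[m]$ for a representation $\mathcal I'$ of the same length. Assume that every constituent of a member of the family is a subrepresentation of some member and a quotient of some member. If $\pi\subset\mathcal I$ is irreducible, then $T_{\lambda}j_!\pi\simeq j_!\pi'[m]$ for an irreducible subrepresentation $\pi'\subset\mathcal I'$.
\end{lem}

\begin{proof}
Let $\mathcal C$ be the finite set of these constituents, and put $\Phi:=T_{\lambda}j_![-m]$. Fix a point $b$ at which some $\Phi\pi$ is non-zero. Choose $\pi\in\mathcal C$ and $i$ with $\HH^i(i_b^*\Phi\pi)\neq0$ and $i$ as large as possible. Write $\pi$ as a quotient of some $\mathcal I$. The kernel has its constituents in $\mathcal C$, so that $\HH^i(i_b^*\Phi\mathcal I)$ surjects onto $\HH^i(i_b^*\Phi\pi)$. Therefore $b$ is semistable and $i=0$. Using subrepresentations, we see that the smallest possible $i$ is $0$ too.

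Thus $\Phi$ induces an exact functor on the representations with constituents in $\mathcal C$. It kills no irreducible representation and it preserves the length of every $\mathcal I$. Hence it sends irreducible representations to irreducible ones.
\end{proof}

\section{The cohomology of the Rapoport-Zink tower at a multiplicity free parameter}

\subsection{The case of corank one}

We begin with general linear groups. Let $\St_{\sigma}$ be the socle of $\sigma(1)\times\sigma$ and let $\Sp_{\sigma}$ be the socle of $\sigma\times\sigma(1)$.

\begin{prop}\label{linear}
We have $T^-_{\sigma(1)^{\dagger}}j_!\St_{\sigma}\simeq T^-_{\sigma^{\dagger}}j_!\Sp_{\sigma}[-1]$.
\end{prop}

\begin{proof}
Let $\Sigma$ be the Jacquet-Langlands transfer of $\St_{\sigma}$, placed at the stable bundle of degree $-1$. Every enlargement of this bundle by one degree is trivial. Hence $T^+j_!\Sigma$ is supported on the semistable locus, where it is the $\Sigma$-part of the cohomology of the Lubin-Tate tower, up to the duality automorphism. By \cite{Boy09,Dat}, this consists of $\St_{\sigma}$ in the middle degree and of $\Sp_{\sigma}$ in the next degree. The accompanying representations of $W$ are irreducible, and the second is the twist of the first by $(-1)$. They are therefore $\sigma(1)$ and $\sigma$. Thus $T^+_{\sigma(1)}j_!\Sigma\simeq j_!\St_{\sigma}$ and $T^+_{\sigma}j_!\Sigma\simeq j_!\Sp_{\sigma}[-1]$, so that both sides are isomorphic to $j_!\Sigma$.
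\end{proof}

Next we treat a central link.

\begin{prop}\label{central}
Let $\tau^+$ be supercuspidal with a multiplicity free semisimple parameter, and assume that its Langlands parameter contains $\rho\boxtimes S_2$. Let $\tau$ be obtained by deleting this summand, and let $(\delta,L)$ be the pair of $\rho(\hf)\rtimes\tau$. Then
$$T_{\rho(1/2)}j_!\tau^+\simeq j_!\delta,\qquad T_{\rho(-1/2)}j_!\tau^+\simeq j_!L[-1].$$
\end{prop}

\begin{proof}
By Lemma \ref{support} we have $T_{\sigma}j_!\tau^+\simeq j_!\B_{\sigma}\tau^+$, so that each $\B_{\sigma}\tau^+$ is indecomposable. By Lemma \ref{jacquet}, $\delta$ can only occur for $\sigma=\rho(\hf)$, and $L$ can only occur for $\sigma=\rho(-\hf)$. If one of them occurs, the complex is a shift of it by Lemma \ref{rigid}. Since $\delta=\tau^+\langle\rho\boxtimes S_2\rangle$, Theorem \ref{HKW} shows that the elliptic pairing of $\B\tau^+$ with $\delta$ is $2\dim\rho$. Each of the two values of $\sigma$ contributes $0$ or $\pm\dim\rho$. Therefore
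$$\B_{\rho(1/2)}\tau^+\simeq\delta[-m],\qquad\B_{\rho(-1/2)}\tau^+\simeq L[-m'],$$
with $m$ even and $m'$ odd.

If $\tau^+$ is a representation of $U_n^-$, Proposition \ref{globalbound} gives $m=0$ and $m'=1$. Otherwise $\delta$ is a representation of $U_n^-$, and the same proposition shows that
$$\RHom(\B_{\sigma}\tau^+,\delta)\simeq\RHom(\tau^+,\B_{\sigma^{\dagger}}\delta)$$
lies in degree $0$. As $\Hom(\delta,\delta)$ and $\Ext^1(L,\delta)$ are non-zero, we find again $m=0$ and $m'=1$.
\end{proof}

It remains to treat the conjugate self-dual constituents and the links which end at one of them. We do both at once, because the monodromy along the link identifies the sign which is changed.

\begin{prop}\label{selfdual}
Let $\tau$ be a discrete series whose parameter $\psi=\bigoplus\rho_i$ is trivial on $\mathrm{SL}_2$, and let $\rho$ be one of the $\rho_i$. Write $(\delta(\tau),L(\tau))$ for the pair of $\rho(1)\rtimes\tau$. Then
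$$T_{\rho}j_!\tau\simeq j_!\tau\langle\rho\rangle,\qquad T_{\rho}T_{\rho(1)}j_!L(\tau)\simeq j_!\delta(\tau)[1].$$
\end{prop}

\begin{proof}
\emph{Step 1.} All the representations with parameter $\psi$ are supercuspidal. By Lemmas \ref{support} and \ref{rigid}, $T_{\rho_i}j_!\tau$ is a shift of $j_!\tau^{(i)}$ for one of them $\tau^{(i)}$. The shift vanishes when $\tau$ lives on $V^-$ by Proposition \ref{globalbound}. It vanishes in general because $T_{\rho_i}$ is an involution exchanging the two spaces. Theorem \ref{HKW} gives
\begin{equation}\label{weak}
\sum_i\dim(\rho_i)[\tau^{(i)}]=\sum_i\dim(\rho_i)[\tau\langle\rho_i\rangle].
\end{equation}
We now consider $\phi=\rho(1)\oplus\psi\oplus\rho(-1)$. Its irreducible representations are the $\delta(\tau')$ and $L(\tau')$, for $\tau'$ with parameter $\psi$. Apply Corollary \ref{commute} and Lemma \ref{propagate} to the two representations $\rho(\pm1)\rtimes\tau$. We get
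\begin{equation}\label{carry}
T_{\rho_i}j_!\delta(\tau)\simeq j_!\delta(\tau^{(i)}),\qquad T_{\rho_i}j_!L(\tau)\simeq j_!L(\tau^{(i)}).
\end{equation}

\emph{Step 2.} By Corollary \ref{commute} we have $\B_{\sigma}(\sigma\rtimes\tau')=0$ for $\sigma=\rho(\pm1)$. In particular
\begin{equation}\label{swap}
\B_{\rho(1)}\delta(\tau)\simeq\B_{\rho(1)}L(\tau)[-1],\qquad\B_{\rho(-1)}L(\tau)\simeq\B_{\rho(-1)}\delta(\tau)[-1].
\end{equation}
By Lemma \ref{support}, $T_{\rho(-1)}j_!\delta(\tau)$ is supported on the semistable locus. By adjunction, it has no map to any shift of $j_!(\rho(1)\rtimes\tau')$. Hence no $\delta(\tau')$ occurs in it, and it is a shift of some $j_!L(\tau')$ by Lemma \ref{rigid}. In the same way, $T_{\rho(1)}j_!L(\tau)$ is a shift of some $j_!\delta(\tau'')$. Thus every $\B_{\sigma}$ sends the irreducible representations with parameter $\phi$ to shifts of irreducible ones.

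Apply Theorem \ref{HKW} to $\delta(\tau)$, whose parameter contains $\rho\boxtimes S_3$. Subtracting the terms given by \eqref{weak} and \eqref{carry}, we are left with
$$[\B_{\rho(1)}\delta(\tau)]+[\B_{\rho(-1)}\delta(\tau)]\equiv2[\delta(\tau\langle\rho\rangle)].$$
Each term on the left is $\equiv$ to a discrete series up to sign. Therefore
\begin{equation}\label{down}
T_{\rho(-1)}j_!\delta(\tau)\simeq j_!L(\tau\langle\rho\rangle)[-m]
\end{equation}
with $m$ odd. If $\tau$ lives on $V^-$, Proposition \ref{globalbound} gives $m=1$. Applying $T_{\rho}$ to \eqref{down} and using \eqref{carry}, we get $m=1$ for the other space too. Inverting \eqref{down} and using \eqref{swap}, we find $\B_{\rho(1)}\delta(\tau)\simeq\delta(\tau\langle\rho\rangle)$.

\emph{Step 3.} It remains to show that $\B_{\rho}\delta(\tau)\simeq\B_{\rho(1)}\delta(\tau)$. Indeed, the first formula then follows from \eqref{carry}, and the second one from \eqref{carry} and \eqref{down}. Both $T_{\rho}$ and $\tau\mapsto\tau\langle\rho\rangle$ are involutions exchanging the two spaces, so we may assume that $\tau$ lives on $V^-$.

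Apply Proposition \ref{globalbound} to $\delta(\tau)$, and keep only the components with parameter $\phi$. Then $Y^i$ has no irreducible direct summand. The kernel $Y^{-1}$ of $\HH^0(\B\mathcal A)\to H^0$ is semisimple by Step 2, hence zero. Since $\HH^1(\B_{\rho}\mathcal A)=0$, the $\rho$-part of $Y^0$ is a quotient of the semisimple module $H^0$, hence zero as well. Thus $\HH^0(\B\mathcal A)\to H^0$ is injective, and bijective on the $\rho$-parts.

By the weight-monodromy property, the monodromy operator maps the $\rho$-part of $H^0$ onto its $\rho(1)$-part. The same is therefore true for $\HH^0(\B\mathcal A)$, and for its direct summand $\HH^0(\B\delta(\tau))$. This gives a non-zero map between the irreducible representations $\B_{\rho}\delta(\tau)$ and $\B_{\rho(1)}\delta(\tau)$.
\end{proof}

\subsection{The general case}

Let $\phi$ be multiplicity free. We first show that all the sheaves $j_!\pi_v$ are translates of a single one.

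\begin{prop}\label{translate}
For every $v\in Q$ we have $T_vj_!\pi_0\simeq j_!\pi_v[h(v)]$.
\end{prop}

\begin{proof}
Every point of $Q$ can be reached from $0$ by moves $v\mapsto v+\lambda$ of the following three types, performed in this order:
\begin{enumerate}[label=(\roman*),noitemsep]
\item $\lambda=e_{\rho}$ with $\rho=\rho^{\dagger}$, and no coordinate of $v$ is $\hf$;
\item $\lambda=\alpha$ is not central, $v_{\alpha}=0$, and no coordinate of $v$ is $\hf$;
\item $\lambda=\alpha/2$ with $\alpha$ central, and $v_{\alpha}\in\{0,\hf\}$.
\end{enumerate}
It suffices to prove that $T_{\lambda}j_!\pi_v\simeq j_!\pi_{v+\lambda}[m]$ for such a move, where $m=h(v+\lambda)-h(v)$.

Let $\mathcal C$ be the set of $w\in Q\cap(v+\mathbb Z\Delta)$ such that, in cases (ii) and (iii), $w_{\alpha}=v_{\alpha}$. For $w\in\mathcal C$ we define a representation $\mathcal I_w$. In case (i), or if $w_{\alpha}=\hf$, it is the representation $\sigma_1\times\cdots\times\sigma_k\rtimes\tau_w$ of an adapted list. Otherwise, the linear independence of $\Delta$ allows us to choose the adapted list so that $\alpha$ is the link of a factor $\sigma_i\times\sigma_{i+1}$ or of the factor $\sigma_k\rtimes\tau_w$. We then replace this factor by its socle.

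By Proposition \ref{rodier}, $\mathcal I_w$ has socle $\pi_w$, and its constituents are the $\pi_{w'}$ for $w'\in\mathcal C$. Inducing from the opposite parabolic subgroup gives a representation of the same kind, of which $\pi_w$ is a quotient. By Corollary \ref{commute} and (E1), the sheaf $T_{\lambda}j_!\mathcal I_w$ can be computed on a single factor of the Levi subgroup. Propositions \ref{linear}, \ref{central} and \ref{selfdual} then give $T_{\lambda}j_!\mathcal I_w\simeq j_!\mathcal I_{w+\lambda}[m]$. Here $\mathcal I_{w+\lambda}$ has the same length as $\mathcal I_w$, and its socle is $\pi_{w+\lambda}$. We conclude by Lemma \ref{propagate}.
\end{proof}

\begin{theo}\label{regular}
Let $v\in Q$ and $\lambda\in X$. Then
$$j^*T_{\lambda}j_!\pi_v\simeq\begin{cases}\pi_{c(v+\lambda)}[h(v+\lambda)-h(v)]&\text{if }\lambda\in X_0,\\0&\text{otherwise.}\end{cases}$$
\end{theo}

\begin{proof}
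By Proposition \ref{translate} we may assume that $v=0$. Put $F(\lambda):=j^*T_{\lambda}j_!\pi_0$.

If $\lambda\notin X_0$, there is a connected component $\Gamma\neq\Gamma^{\dagger}$ such that $\deg_{\Gamma}(\lambda)>0$. No link joins $\Gamma$ to its complement, so that $\pi_0\simeq\pi'\rtimes\pi''$ where $\pi'$ has cuspidal support $\Gamma$. Thus $F(\lambda)=0$ by Corollary \ref{commute}.

Let $\lambda\in X_0$ and $\alpha\in\Delta$. Write $\alpha=e_{\sigma(1)}-e_{\sigma}$, and let $\Gamma=\{\sigma(1),\sigma(2),\ldots\}$ be the part of the connected component which lies above the link. Replacing the link by its conjugate dual if necessary, we may assume that $\Gamma$ is disjoint from $\Gamma^{\dagger}$. Then $\deg_{\Gamma}(\lambda)$ is $2\lambda_{\alpha}$ if $\alpha$ is central, and $\lambda_{\alpha}$ otherwise. By Proposition \ref{rodier}, there are exact sequences
$$0\to\pi_{\alpha}\to\pi'\rtimes\pi''\to\pi_0\to0,\qquad0\to\pi_0\to\pi'^{\dagger}\rtimes\pi''\to\pi_{\alpha}\to0,$$
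where $\pi'$ has cuspidal support $\Gamma$. By Corollary \ref{commute}, the functor $j^*T_{\lambda}j_!$ kills the first middle term if $\lambda_{\alpha}>0$, and the second one if $\lambda_{\alpha}<0$. Since $j_!\pi_{\alpha}\simeq T_{\alpha}j_!\pi_0[-1]$, we obtain
$$F(\lambda+\alpha)\simeq F(\lambda)\ \text{ if }\lambda_{\alpha}>0,\qquad F(\lambda+\alpha)\simeq F(\lambda)[2]\ \text{ if }\lambda_{\alpha}<0.$$
The complexes $\pi_{c(\lambda)}[h(\lambda)]$ satisfy the same relations. These relations reduce us to the case $\lambda\in Q$, which is Proposition \ref{translate}.
\end{proof}

We now deduce the first theorem of the introduction. By \eqref{split} we have
$$\textstyle\bigwedge^r\mathcal V\simeq\displaystyle\bigoplus_{(r_{\sigma})}\ \bigotimes_{\sigma}\Big(\mathcal V_{\sigma}^{\otimes r_{\sigma}}\otimes\textstyle\bigwedge^{r_{\sigma}}\sigma\Big).$$
On each line bundle $\mathcal V_{\sigma}$, the operator $t$ is an element of the maximal ideal of $\mathcal O_{\phi}$, which kills $j_!\pi_v$. Hence \eqref{hecke} and Theorem \ref{regular} give
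$$\B^{(r)}\pi_v\simeq\bigoplus_{(r_{\sigma}),\ \lambda\in X_0}\pi_{c(v+\lambda)}[h(v+\lambda)-h(v)]\boxtimes\bigotimes_{\sigma}\textstyle\bigwedge^{r_{\sigma}}\sigma.$$
The map $e_{\sigma}\mapsto-e_{\sigma^{\vee}}$ identifies the data $(X,\Delta,Q)$ of $\phi$ with those of $\phi^{\vee}$. Under this identification, the contragredient preserves the coordinates $v_{\alpha}$ and commutes with the changes of sign. Applying the last formula to $\pi_v^{\vee}$ and dualizing therefore replaces $\lambda$ by $-\lambda$. The corresponding summand of $\E^{\bullet}(\pi_v)$ lies in degree $d+h(v-\lambda)-h(v)$, as claimed.

\begin{corol}\label{hyperspecial}
Assume that $\phi$ is a sum of $n$ distinct unramified characters. The hyperspecial invariants of $\E^{\bullet}(\pi_v)$ have a basis indexed by the sets $\Sigma$ of $r$ constituents such that $\lambda=\sum_{\sigma\in\Sigma}e_{\sigma}$ lies in $X_0$ and $\lambda_{\alpha}-v_{\alpha}\in\mathbb Z_{\geq0}$ for all $\alpha$. The group $W$ acts on the corresponding line by $\prod_{\sigma\in\Sigma}\sigma$, and its degree is
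$$rs-h(v)-2\sum_{\alpha\in\Delta}(\lambda_{\alpha}-v_{\alpha}).$$
\end{corol}

\begin{proof}
The spherical representation with parameter $\phi$ is the socle of the antidominant principal series. It is therefore the one whose coordinates along $\Delta$ all vanish.
\end{proof}

\section{The cohomology of the supersingular locus for $n=3,4$}

\subsection{The remaining representations}

From now on the signature is $(1,n-1)$ with $n=3$ or $4$. The only proper Levi subgroup of $U_n^-$ up to conjugacy is $E^{\times}\times U_{n-2}^-$. Every irreducible representation $\tau$ of $U_{n-2}^-$ is supercuspidal, with a multiplicity free parameter. This parameter is either a sum of conjugate self-dual representations, or it is $\rho(\hf)\oplus\rho(-\hf)$ and $\tau$ is a character $\kappa$ of $U_2^-$.

Hence the parameter of $\chi\rtimes\tau$ has a repeated constituent only if $\chi=\chi^{\dagger}$, or if $\tau=\kappa$ and $\chi=\rho(\pm\hf)$. By Section 1.2, a supercuspidal representation has a repeated constituent only if its Langlands parameter is $\rho\boxtimes(S_3\oplus S_1)$. These are the three families of the introduction. The second one is the easiest.

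\begin{prop}\label{second}
Let $\pi=\rho(\hf)\rtimes\kappa$. Then
$$\B_{\rho(1/2)}\pi\simeq\rho(\hf)\rtimes\St_{\kappa},\qquad\B_{\rho(-1/2)}\pi\simeq(\rho(-\hf)\rtimes\kappa)[-1].$$
\end{prop}

\begin{proof}
The reducibility point of $\rho(x)\rtimes\kappa$ is $x=\frac32$. Thus $\pi$ is irreducible, and it is isomorphic to $\sigma\rtimes\kappa$ for both $\sigma=\rho(\pm\hf)$. We compute $\B_{\sigma}\pi$ from the presentation $\sigma\rtimes\kappa$. In Proposition \ref{filtration}, the piece given by $T^+$ is killed by $j^*$, and the piece given by $T^-$ belongs to $\sigma^{\dagger}\neq\sigma$. Hence $\B_{\sigma}\pi\simeq\sigma\rtimes\B_{\sigma}\kappa$, and we apply Proposition \ref{central}.
\end{proof}

\subsection{Induction from a conjugate self-dual character}

\begin{prop}\label{first}
If $\chi=\chi^{\dagger}$, then $\B_{\sigma}(\chi\rtimes\tau)\simeq\chi\rtimes\B_{\sigma}\tau$ for every $\sigma$. If $\chi\rtimes\tau=\pi\oplus\pi'$ is reducible and $\sigma$ occurs in the parameter of $\tau$, then $\B_{\sigma}\pi$ and $\B_{\sigma}\pi'$ are indecomposable.
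\end{prop}

\begin{proof}
If $\sigma\neq\chi$ is a constituent, it has multiplicity one. Corollary \ref{commute} and Lemma \ref{support} give $T_{\sigma}j_!(\chi\rtimes\tau)\simeq j_!(\chi\rtimes\B_{\sigma}\tau)$. This also proves the last assertion, since in the reducible case $\chi$ does not occur in the parameter of $\tau$. It remains to compute $\B_{\chi}$, which we do by deforming $\chi$.

Put $R=\Ql[[u]]$ and $R_0=\Ql[[u^2]]$. Let $\widetilde{\chi}$ be the twist of $\chi$ by the unramified character $p\mapsto\exp(u)$, and let $\mathcal P=\widetilde{\chi}\rtimes\tau$. This is the extension of scalars to $\mathcal O_{\phi}$ of Bernstein's projective generator of the block. The ring $\End(\mathcal P)$ has center $R_0$ and is free of rank $2$ over $R$. After inverting $u$, it is generated over $R$ by an invertible intertwining operator $A$ such that $Au=-uA$. In particular $R$ is its own centralizer. The element $u^2$ comes from the function $\hf\mathrm{tr}(t^2\,|\,\mathcal V_{\chi})\in\mathcal O_{\phi}$.

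By Proposition \ref{filtration}, the sheaf $\mathcal K:=T_{\chi}j_!\mathcal P$ has a filtration with graded pieces
$$\mathcal K^-,\qquad j_!\mathcal P',\qquad\mathcal K^+,$$
on which $t$ acts by $-u$, $0$ and $u$ respectively. Here $\mathcal P'=\widetilde{\chi}\rtimes\B_{\chi}\tau$, and $\mathcal K^{\pm}$ is an Eisenstein series of degree $\pm1$. As $j^*\mathcal K^+=0$, we get a triangle
$$j^*\mathcal K^-\to\B_{\chi}\mathcal P\to\mathcal P'.$$
After inverting $u$, the filtration splits into the eigenspaces of $t$. The operator $A$ commutes with $t$ and anticommutes with $u$, so that it exchanges $\mathcal K^-$ and $\mathcal K^+$. Hence the cohomology of $j^*\mathcal K^-$ is $u$-torsion.

\emph{The irreducible case.} Assume that $\pi=\chi\rtimes\tau$ is irreducible. Its Jacquet module has length $2$, so that $\mathcal P\simeq\mathcal P_0^{\oplus2}$ where $\mathcal P_0$ is the projective cover of $\pi$. Comparing ranks, we get $\End(\mathcal P_0)=R_0$ and $\End(\mathcal P)=\mathrm M_2(R_0)$. The element $u$ is not scalar modulo $u^2$, so its commutators generate the unit ideal of $\mathrm M_2(R_0)$.

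Since $\mathcal P'$ is torsion free, the torsion submodule of $\HH^i(\B_{\chi}\mathcal P)$ is the image of $\HH^i(j^*\mathcal K^-)$. It is stable under $\End(\mathcal P)$. The element $u$ acts on it as $-t$, which commutes with $\End(\mathcal P)$. Therefore it is zero. It follows that $\B_{\chi}\mathcal P$ lies in degree $0$ and embeds into $\mathcal P'$ with torsion cokernel.

If $\chi$ does not occur in the parameter of $\tau$, then $\mathcal P'=0$ and we are done. Otherwise $\pi'=\chi\rtimes\tau\langle\chi\rangle$ is irreducible too. Its block is equivalent to the category of $R_0$-modules, and $\B_{\chi}\mathcal P_0$ corresponds to a torsion free module of rank one. Thus $\B_{\chi}\mathcal P_0$ is the projective cover of $\pi'$. Taking the cone of $u^2$, we obtain $\B_{\chi}\pi\simeq\pi'$.

\emph{The reducible case.} Now $\chi$ is good and does not occur in the parameter of $\tau$. We have a triangle
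$$\mathcal K^-\xrightarrow{f}\mathcal K\xrightarrow{g}\mathcal K^+,$$
and we must show that $j^*\mathcal K^-=0$. By Harish-Chandra's criterion for reducibility \cite{Silberger}, the intertwining operator is regular and invertible at $u=0$. Hence we may take $A$ to be an automorphism of $\mathcal P$.

We claim that $t=\theta u$ for an endomorphism $\theta$ of $\mathcal K$. The pairing on $\mathcal V_{\chi}$ given by \eqref{split} becomes symmetric after a correction by $\exp(t/2)$, and $t$ is antisymmetric for it. As $\mathcal V_{\chi}$ has rank $2$, the operator $t$ factors as
$$\mathcal V_{\chi}\xrightarrow{\ 1\otimes z\ }\mathcal V_{\chi}\otimes\det\mathcal V_{\chi}\xrightarrow{\ \sim\ }\mathcal V_{\chi}$$
for a section $z$ of $\det\mathcal V_{\chi}$. The line bundle $\det\mathcal V$ acts by the central modification $\mathcal F\mapsto\mathcal F(D-\overline D)$, which commutes with $\Eis$. Hence it acts on $j_!\mathcal P$ through its action on $\tau$. By Corollary \ref{commute}, $\bigotimes_{\sigma\neq\chi}\mathcal V_{\sigma}^{\otimes\dim\sigma}$ acts on $j_!\mathcal P$ in the same way. We deduce an $R$-linear isomorphism $\det\mathcal V_{\chi}*j_!\mathcal P\simeq j_!\mathcal P$. Through it, $z$ becomes an $R$-linear endomorphism of $\mathcal P$, that is an element of $R$. It is not a unit, because $t$ is not invertible. So it is divisible by $u$, which proves the claim.

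By (E3), we have $\mathcal K^-=i_{b\sharp}\mathcal Q^-$ and $\mathcal K^+=i_{b!}\mathcal Q^+$ for the same point $b$, where $\mathcal Q^{\pm}$ are shifts of projective objects without $u$-torsion. Therefore $\End(\mathcal K^-)$, $\End(\mathcal K^+)$ and $\Hom(\mathcal K^-,\mathcal K^+)$ are torsion free, and identities in them can be checked after inverting $u$. Once $u$ is inverted, $e:=(1-\theta)/2$ is the projector onto $\mathcal K^-$ along $\mathcal K^+$.

Thus $gef=0$, so that $ge=e^+g$ for some $e^+\in\End(\mathcal K^+)$. Inverting $u$ shows that $e^+=0$. Hence $e=fq$ for some $q:\mathcal K\to\mathcal K^-$. Inverting $u$ once more, we find
$$qf=\mathrm{id},\qquad qAf=0.$$
Now apply $j^*$. The map $j^*f$ is an isomorphism because $j^*\mathcal K^+=0$, and hence so is $j^*q$. The zero map $j^*(qAf)$ is then an automorphism of $j^*\mathcal K^-$, which must vanish.
\end{proof}

\subsection{The supercuspidal representations with a repeated constituent}

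Let $n=4$ and $\phi=\rho(1)\oplus\rho^{\oplus2}\oplus\rho(-1)$, where $\rho$ is a good character. The representation $\rho\rtimes1$ of $U_2^+$ is a sum $\vartheta_+\oplus\vartheta_-$. By the Langlands classification, $U_4^+$ has five irreducible representations with parameter $\phi$. They are two discrete series $\delta_{\pm}$, the Langlands quotients $L_{\pm}$ of $\rho(1)\rtimes\vartheta_{\pm}$, and the Langlands quotient $\Theta$ of $\St_{\rho}\rtimes1$.

Write $(x,y)$ for the character $\rho(x)\boxtimes\rho(y)$ of the torus. The Jacquet module of $\rho(1)\rtimes\vartheta_{\pm}$ consists of $(1,0)$, $(0,1)$, $(0,-1)$ and $(-1,0)$. That of $\St_{\rho}\rtimes1$ consists of $(1,0)$ twice, $(0,1)$ and $(0,-1)$. By Casselman's criterion and Aubert duality, the Jacquet modules of the irreducible representations are therefore
$$\delta_{\pm}:\ (1,0),\qquad\Theta:\ (0,1)+(0,-1),\qquad L_{\pm}:\ (-1,0).$$
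The same two induced representations show that the elliptic pairings of $\delta_{\pm}$, $\Theta$ and $L_{\pm}$ with $\delta_++\delta_-$ are $1$, $-2$ and $1$.

\begin{prop}\label{third}
Let $\tau$ be one of the two supercuspidal representations of $U_4^-$ with parameter $\phi$. Then
$$\B_{\rho(1)}\tau\simeq\delta,\qquad\B_{\rho}\tau\simeq\Theta[-1],\qquad\B_{\rho(-1)}\tau\simeq L[-2],$$
with $\delta\in\{\delta_{\pm}\}$ and $L\in\{L_{\pm}\}$. The two choices of $\tau$ give distinct $\delta$ and distinct $L$.
\end{prop}

\begin{proof}
By Lemma \ref{jacquet}, the constituents of the three complexes belong to $\{\delta_{\pm}\}$, $\{\Theta\}$ and $\{L_{\pm}\}$ respectively. The functors $T_{\rho(\pm1)}$ are equivalences. By Lemmas \ref{support} and \ref{rigid}, the two outer complexes are therefore shifts of irreducible representations.

Hecke operators are compatible with twists by characters, so we may assume that $\rho$ is the unramified quadratic character. By \cite{Muller} Section 4.3, $\HH^5_c(\mathcal M_{K_0},\Ql)$ is compactly induced from the cuspidal unipotent representation of a maximal parahoric subgroup of $J(\Qp)$. Its restriction to $U_4^-$ contains two distinct supercuspidal representations, induced from non-conjugate parahoric subgroups. Hence there are two supercuspidal representations $\tau$ such that $\HH^2(\B\tau)$ has a non-zero vector fixed by some hyperspecial subgroup. Their parameter is unramified. It is not multiplicity free, since otherwise $\B\tau$ would lie in degrees $0$ and $1$ by Theorem \ref{regular}. Thus they are the two representations of the statement. The spherical representations with parameter $\phi$ are among the $L_{\pm}$, so that $\B_{\rho(-1)}\tau\simeq L[-2]$.

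To pass to the other two complexes, we combine Proposition \ref{linear} with Lemma \ref{jacquet} for the Siegel parabolic subgroup. For $\sigma=\rho(-1)$ and for $\sigma=\rho$, we obtain
\begin{equation}\label{bridge}
\RHom(\B_{\sigma(1)}\tau,\St_{\sigma}\rtimes1)\simeq\RHom(\B_{\sigma}\tau,\Sp_{\sigma}\rtimes1)[-1].
\end{equation}
The Jacquet modules of $\delta$, $\Theta$ and $L$ along this parabolic subgroup are $\St_{\rho}$, $\Sp_{\rho}\oplus\St_{\rho(-1)}$ and $\Sp_{\rho(-1)}$. Let $\Sigma$ be $\St_{\sigma}$ or $\Sp_{\sigma}$, and let $Y$ be a non-zero representation of $\GL_2(E)$ of finite length with all constituents $\Sigma$. Then $\Ext^i(Y,\Sigma)$ is non-zero exactly for $i=0,1$.

For $\sigma=\rho(-1)$, the right side of \eqref{bridge} is thus non-zero exactly in degrees $-1$ and $0$. If $a\leq a'$ are the extreme degrees of $\B_{\rho}\tau$, the extreme degrees of the left side are $-a'$ and $1-a$. Hence $\B_{\rho}\tau$ is non-zero and lies in degree $1$. For $\sigma=\rho$, the lowest degree on the right side of \eqref{bridge} is then $0$, so that $\B_{\rho(1)}\tau$ lies in degree $0$.

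Let $l$ be the length of $\HH^1(\B_{\rho}\tau)$. Pairing Theorem \ref{HKW} with $\delta_++\delta_-$ gives $1+2l+1=3+1$, so that $l=1$. The last assertion holds because $T_{\rho(\pm1)}$ are equivalences.
\end{proof}

\subsection{The automorphic description}

\begin{theo}\label{main}
In signatures $(1,2)$ and $(1,3)$, all the groups $\HH^i_{\mathrm{ss}}(\xi)$ are given by \eqref{global} and by the formulas in the two theorems of the introduction.
\end{theo}

\begin{proof}
The isomorphism \eqref{global} is Proposition \ref{uniformization}. The multiplicity free parameters were treated in Section 4.2. By Section 5.1, the other ones are covered by Propositions \ref{second}, \ref{first} and \ref{third}. In each case $t$ acts by zero, because either $\B_{\sigma}\pi$ is irreducible or it is induced $W$-equivariantly from $U_{n-2}$. Finally, the $\sigma$-part of $\E^i(\pi)$ is $\HH^{n-1-i}(\B_{\sigma^{\vee}}\pi^{\vee})^{\vee}\boxtimes\sigma$, and parabolic induction commutes with contragredients.
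\end{proof}

\begin{ex}
Let $n=3$, and identify $U_3^-$ with $U_3^+$ by rescaling the form. Let $\kappa$ be a character with parameter $\rho(1)\oplus\rho\oplus\rho(-1)$. For a parameter $\rho(\hf)\oplus\rho(-\hf)\oplus\chi$ with a central link, let $\pi^n$, $\pi^s$ and $\pi^2$ be its non-tempered, supercuspidal and non-supercuspidal square integrable representations. The groups $\E^i(\pi)$ are as follows.
\begin{center}\small
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c|cccc}
$\pi$&$\E^0$&$\E^1$&$\E^2$&$\E^3$\\\hline
$\kappa$&$\kappa\boxtimes\rho(1)$&$0$&$\kappa\boxtimes\rho$&$\St_{\kappa}\boxtimes\rho(-1)$\\
$\St_{\kappa}$&$0$&$\kappa\boxtimes\rho(1)$&$\St_{\kappa}\boxtimes(\rho\oplus\rho(-1))$&$0$\\
$\pi^n$&$0$&$\pi^s\boxtimes\rho(\hf)$&$\pi^n\boxtimes\chi$&$\pi^s\boxtimes\rho(-\hf)$\\
$\pi^s$&$0$&$\pi^n\boxtimes\rho(\hf)$&$\pi^s\boxtimes\chi\ \oplus\ \pi^2\boxtimes\rho(-\hf)$&$0$\\
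$\pi^2$&$0$&$0$&$\pi^2\boxtimes\chi\ \oplus\ \pi^s\boxtimes(\rho(\hf)\oplus\rho(-\hf))$&$0$
\end{tabular}
\end{center}
Every other representation contributes only in degree $2$.
\end{ex}

\begin{rk}
Taking $K_0$-invariants in Theorem \ref{main} gives back the description of \cite{Muller}. For instance, the only entries of the table which can be spherical are $\kappa$ and $\pi^n$. Thus the unramified characters contribute to $\HH^0$, the Steinberg and cuspidal unipotent representations to $\HH^1$, and the spherical representations to $\HH^2$. Up to the twist by $\eta_{\Pi_p}$, the Frobenius acts on these four contributions by $1$, $1$, $-p$ and $p^2$ respectively.
\end{rk}

\end{document}
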